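\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ve}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bz}{\mathbf z}
\newcommand{\br}{\mathbf r}
\newcommand{\bg}{\mathbf g}
\newcommand{\bN}{\mathbf N}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Breakdown of the boundary layer scaling]{Finite time breakdown of the boundary layer scaling for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the two-dimensional Navier--Stokes equations with the no-slip condition, with or without the Coriolis force, it is proved that the boundary layer scaling breaks down in finite time whenever the outer flow is close to a steady flow with a nondegenerate rear stagnation point. Before a time independent of the viscosity $\ve$, the normal velocity differs from that of the outer flow by at least $\ve^{1/2-\gamma}$ with $\gamma>0$, whereas boundary layer theory gives $\ve^{1/2}$. This applies to every smooth body started impulsively, in particular to the circular cylinder. No symmetry, analyticity or largeness of the data is assumed, and no perturbation is added to the flow.
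\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the behaviour, for small viscosity $\ve>0$, of the solution to
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t\bu+\bu\cdot\nabla\bu+f\bu^\perp+\nabla p-\ve\Delta\bu=\tau,\qquad \dv\bu=0,\\[4pt]
\bu|_\Gamma=0,\qquad \bu|_{t=0}=\bu^E|_{t=0},
\end{array}\right.
\end{equation}
in a bounded or exterior domain $\mathcal D\subset\mathbb R^2$ with smooth compact boundary $\Gamma$. Here $\bu^\perp=(-u_2,u_1)$, the function $f$ on $\mathcal D$ is the Coriolis parameter, $\tau$ is a force, and the outer flow $\bu^E$ is a smooth solution of
\begin{equation}\label{Euler}
\partial_t\bu^E+\bu^E\cdot\nabla\bu^E+f(\bu^E)^\perp+\nabla p^E=\tau,\qquad \dv\bu^E=0,\qquad \bu^E\cdot\bn|_\Gamma=0 .
\end{equation}
We write $d$ for the distance to $\Gamma$, $\bn=\nabla d$, $\be=-\bn^\perp$ for the unit tangent, and $x$ for the arclength on $\Gamma$ in the direction of $\be$.

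When $f=0$, $\tau=0$ and $\bu^E$ is the potential flow past a body, \eqref{NS} describes a body started impulsively from rest. When $f$ is linear with slope $\beta$, it is the homogeneous model of the wind-driven ocean circulation \cite{DG,Ped}. Boundary layer theory predicts that near $\Gamma$
$$\bu\cdot\be\approx u^P(t,x,d/\sqrt\ve),\qquad \bu\cdot\bn\approx\sqrt\ve\,v^P(t,x,d/\sqrt\ve),$$
where, with $U^E=\bu^E\cdot\be|_\Gamma$, the profile solves the Prandtl equation
\begin{equation}\label{Prandtl}
\partial_tu^P+u^P\partial_xu^P+v^P\partial_yu^P-\partial_y^2u^P=\partial_tU^E+U^E\partial_xU^E,\qquad \partial_xu^P+\partial_yv^P=0 .
\end{equation}
For $\beta=\ve^{-1/2}$ an integral term is added, which gives the geophysical boundary layer problem of Wang and Wang \cite{WW}. In both cases the theory rests on the scaling law
\begin{equation}\label{law}
(\bu-\bu^E)\cdot\bn=O(\sqrt\ve),
\end{equation}
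which says that the layer stays slender and follows the wall. Prandtl \cite{Pr} expected it to fail where the outer flow slows down, since the layer should separate there.

The equation \eqref{Prandtl} is locally well posed for monotone data \cite{OS,AWXY,MW} and for analytic or Gevrey data \cite{SC,DGV}. Van Dommelen and Shen \cite{vDS} found numerically that it develops a singularity on the impulsively started cylinder. Blowup was proved by E and Engquist \cite{EE} for a trivial outer flow, by Kukavica, Vicol and Wang \cite{KVW} for the outer flow of the cylinder, and in \cite{WW} for the geophysical problem; a precise description is given in \cite{CGIM}. These proofs use a closed equation on a normal line on which $u^P$ vanishes. They need suitably chosen initial data and do not cover the impulsive start, where the computed singularity lies off this line. Separation for the inviscid and the steady versions of \eqref{Prandtl} is described in \cite{CGM} and \cite{DM}.

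Much less is known for the Navier--Stokes flow itself. In a half space the expansion, and with it \eqref{law}, holds for a short time for data that are analytic near the wall \cite{SC,Ma,KNVW}; see \cite{ACS} for analytic impulsive data. Grenier \cite{Gr} and Grenier and Nguyen \cite{GN} disproved the expansion for $\ve$-dependent perturbations of unstable shear layers. For the impulsively started cylinder and for vortical flows near a wall, departures from the boundary layer scaling are seen in computations \cite{GSSC,NWKFS,CB}, but to our knowledge they have not been proved. A singularity of \eqref{Prandtl} would not settle the matter. The expansion is not known to hold up to the singular time, and the bound \eqref{law} does not produce a classical solution of \eqref{Prandtl} in the limit.

Our aim is to prove that \eqref{law} fails in finite time, by a power of $\ve$, for the solution of \eqref{NS} itself. We argue by contradiction. If \eqref{law} holds up to a factor $\ve^{-o(1)}$, then the joint distribution of tangential velocity and vorticity along the normals satisfies transport inequalities from which the normal velocity has disappeared. They show that reversed flow cannot enter a region of favourable pressure gradient, and this limits the amount of slow fluid near the rear stagnation point. On the other hand, the outer flow amplifies the velocity deficit near that point faster than viscosity can dilute it. A Lyapunov functional shows that the two facts are incompatible.

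Several of the tools are classical. The energy estimate uses Kato's corrector \cite{Ka}; conditions involving the normal velocity were used for a similar purpose in \cite{Wa,CEIV}. The barriers for the velocity and the vorticity are modelled on those for the Prandtl equation in \cite{OS}. The distribution function is used in the spirit of kinetic formulations \cite{LPT} and of the Lagrangian description in \cite{vDS,CGM}. The control of dilution adapts the decay of the Fisher information under the heat flow \cite{Mc}.

To state the results, we fix a time-independent field $\bar\bu$ which is bounded, divergence free and tangent to $\Gamma$, with $\nabla\bar\bu\in H^m(\mathcal D)$ for all $m$. We put $U=\bar\bu\cdot\be|_\Gamma$ and assume that there is a nondegenerate rear stagnation point, which we place at $x=0$:
\begin{equation}\label{rear}
U(0)=0,\qquad U'(0)<0 .
\end{equation}
Throughout, $f$ is smooth and bounded with all its derivatives, and $\bu^E-\bar\bu\in C^\infty([0,T];H^m)$ for all $m$. By the classical two-dimensional theory (see \cite{So}), \eqref{NS} then has a unique solution with $\bu-\bu^E\in C([0,T];L^2)\cap L^2(0,T;H^1)$, and $\bu-\bu^E$ is smooth with values in every $H^m$ for $t>0$.

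\begin{theorem}\label{main}
Assume \eqref{rear}, and let $d_0>0$ be small. There exist $T<\infty$, $\gamma>0$ and $\ve_0>0$, depending only on $\mathcal D$, $\bar\bu$ and $d_0$, with the following property. If $0<\ve\le\ve_0$ and $\bu^E$ solves \eqref{Euler} on $[0,T]$ with
$$\|\bu^E-\bar\bu\|_{C^1([0,T];H^4)}\le\gamma,\qquad \|f\|_{W^{1,\infty}}\le\ve^{-\gamma},$$
then the solution of \eqref{NS} satisfies
\begin{equation}\label{concl}
\sup_{0<t<T}\ \sup_{d<d_0}\ |(\bu-\bu^E)\cdot\bn|\ \ge\ \ve^{\frac12-\gamma}.
\end{equation}
\end{theorem}

In particular we obtain the following result for the impulsive start.

\begin{theorem}\label{body}
Let $\mathcal D$ be the exterior of a smooth Jordan curve, let $f=0$ and $\tau=0$, and let $\bu^E$ be the steady potential flow with a nonzero velocity at infinity and no circulation. For each small $d_0>0$ there are $T<\infty$ and $\gamma>0$ such that \eqref{concl} holds for all sufficiently small $\ve$.
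\end{theorem}

\begin{remark}
The hypothesis on $\bu^E$ is an open condition, so the breakdown is stable. Any $\bar\bu$ is a steady ocean circulation for a suitable wind $\tau$. An unforced example with $f=\beta X_1$ is the double gyre in the disc $|X|<1$ with stream function $\beta X_1(|X|^2-1)/8$. Some condition such as \eqref{rear} is needed, since for $f=0$ circular flows in a disc have no normal velocity at any time.
\end{remark}

\begin{remark}
The proof gives no values for $T$ and $\gamma$. It does not decide whether \eqref{concl} is first reached through the eruption computed in \cite{vDS} or through an earlier instability. It does not cover the scaling $\beta=\ve^{-1/2}$ of \cite{WW}, and it leaves open the inviscid limit in $L^2$.
\end{remark}

In Section 2 we assume that Theorem \ref{main} is false, and derive estimates and a family of entropy inequalities in the boundary layer. In Section 3 we show that they contradict \eqref{rear}. A weight used there is constructed in the Appendix.

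\section{Estimates in the boundary layer}

Suppose that Theorem \ref{main} is false. Then for each integer $n$ there are $\ve\le1/n$, $f$ and $\bu^E$ such that, with
$$\bw=\bu-\bu^E,\qquad \delta=\sqrt\ve,\qquad K=\ve^{-1/n},$$
one has $\|\bu^E-\bar\bu\|_{C^1([0,n];H^4)}\le 1/n$, $\|f\|_{W^{1,\infty}}\le K$, and
\begin{equation}\label{hyp}
|\bw\cdot\bn|\le K\delta\qquad\text{for }0<t<n,\ d<d_0 .
\end{equation}
We omit the index $n$. From now on $T$ is an arbitrary fixed time and $n$ is large. We write $A\lesssim B$ if $A/B$ is bounded independently of $n$. Exponents denoted by $C$ are absolute constants.

\begin{definition}
A quantity depending on $n$ is \emph{negligible} if it is $O(\delta^c)$ for some $c>0$.
\end{definition}

Positive powers of a negligible quantity, and its products with $K^C$, are negligible.

We denote the norm and the inner product of $L^2(\mathcal D)$ by $\|\cdot\|$ and $(\cdot,\cdot)$. We fix a smooth nonincreasing function $\chi$ which equals $1$ on $(-\infty,1]$ and vanishes exactly on $[2,\infty)$. Let $\tilde d$ be a smooth nondecreasing function of $d$ which equals $d$ for $d\le d_0/2$ and is constant for $d\ge d_0$. We put $\nabla^\perp=(\partial_2,-\partial_1)$, $\Omega=\rot\bu=\partial_2u_1-\partial_1u_2$ and $\Omega'=\rot\bw$, so that $\Delta\bu=\nabla^\perp\Omega$. With $\pi=p-p^E$ and $\bg=\partial_t\bu^E+\bu^E\cdot\nabla\bu^E$, the momentum equation reads
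\begin{equation}\label{mom}
\partial_t\bu+\bN+\nabla\pi=\ve\Delta\bu,\qquad \bN=\bu\cdot\nabla\bu-\bg+f\bw^\perp .
\end{equation}

In the collar $d<d_0$ we use the coordinates $x$ and $y=d/\delta$. Let $J=1-\kappa(x)d$, where $\kappa$ is the curvature, and set
$$u=\bu\cdot\be,\quad v=\delta^{-1}J\,\bu\cdot\bn,\quad w=\bw\cdot\be,\quad W=\bw\cdot\bn,\quad \omega=\delta\Omega,\quad \omega_0=\omega|_{y=0}.$$
Then $u_x+v_y=0$, and $|v|\lesssim K+y$ by \eqref{hyp}. Finally, $g^E=\bg\cdot\be|_\Gamma$ converges uniformly to $g=UU'$ as $n\to\infty$.

\subsection{A priori estimates}

\begin{lemma}\label{energy}
For $0<t\le T$,
\begin{align}
\|\bw(t)\|^2+\ve\int_0^t\|\nabla\bw\|^2&\lesssim K^2\delta\sqrt t,\label{E1}\\
\|\tilde d\,\nabla\bw(t)\|^2+\ve\int_0^t\|\tilde d\,\nabla\Omega'\|^2&\lesssim K^C\delta .\label{E2}
\end{align}
\end{lemma}

\begin{proof}
Fix $t_*\le T$ and let $l=\delta\sqrt{t_*}$. In the collar $\bu^E=\nabla^\perp\psi^E$ with $\psi^E|_\Gamma=0$. The field $\bz=-\nabla^\perp(\chi(d/l)\psi^E)$ is supported in $d\le2l$, equals $-\bu^E$ on $\Gamma$, and satisfies $|\bz|+|\bz_t|+|\bz_x|+l|\partial_d\bz|\lesssim1$. The difference $\br=\bw-\bz$ vanishes on $\Gamma$, and
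$$\br_t+\bu\cdot\nabla\br+\nabla\pi-\ve\Delta\br=-\bz_t-\bu\cdot\nabla\bz-\bw\cdot\nabla\bu^E-f\bw^\perp+\ve\Delta(\bu^E+\bz).$$
By \eqref{hyp}, $|\bu\cdot\nabla\bz|\lesssim K\delta/l+1+|\br|$. Also $\|\br\|_{L^1(d<2l)}\lesssim l^{3/2}\|\nabla\br\|$ and $(f\bw^\perp,\br)=(f\bz^\perp,\br)$. Hence
$$\frac{d}{dt}\|\br\|^2+\ve\|\nabla\br\|^2\lesssim\|\br\|^2+K^2l+\ve/l .$$
Since $\|\br(0)\|^2\lesssim l$ and $\ve t_*/l=l$, we get \eqref{E1} at $t=t_*$.

Next, $\Omega'_t+\bu\cdot\nabla\Omega'-\ve\Delta\Omega'=\bw\cdot\nabla(f-\rot\bu^E)+\ve\Delta\rot\bu^E$. We multiply by $\tilde d^2\Omega'$ and use $|\bu\cdot\nabla\tilde d|\lesssim K\delta+\tilde d$ to obtain
$$\frac{d}{dt}\|\tilde d\,\Omega'\|^2+\ve\|\tilde d\,\nabla\Omega'\|^2\lesssim\|\tilde d\,\Omega'\|^2+K^2\ve\|\Omega'\|^2+K^2\|\bw\|^2+\ve^2 .$$
As $\tilde d\,\bw\in H^1_0$, we have $\|\tilde d\,\nabla\bw\|\lesssim\|\tilde d\,\Omega'\|+\|\bw\|$. So \eqref{E2} follows from \eqref{E1}, provided that $\|\tilde d\,\Omega'(t)\|\to0$ as $t\to0$ for fixed $n$.

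To check this, start \eqref{NS} from the data $(\bu^E+\bz)(0)$, which vanish on $\Gamma$, and let $l\to0$. Then $\|\bz\|+\|\tilde d\rot\bz\|\to0$, and the solutions converge in the energy space. For them the weighted identity holds down to $t=0$. Without using \eqref{hyp}, its transport term is at most $C\|\Omega'\|(\|\tilde d\,\Omega'\|+\|\bw\|_{L^4}\|\tilde d\,\Omega'\|_{L^4})$. The inequalities of Ladyzhenskaya and Gronwall give, in the limit, $\|\tilde d\,\Omega'(t)\|^2\le C_n\int_0^t(1+\|\Omega'\|^2)$.
\end{proof}

Set $Z=\delta\|\nabla\bu\|^2$ and $P=\delta^3\|\nabla^2\bu\|^2$. By \eqref{E1}, $\int_0^tZ\lesssim K^2\sqrt t$.

\begin{lemma}\label{L4}
For $0<t\le T$ and $1\le Y\le d_0/(2\delta)$,
\begin{equation}\label{tail}
\int_\Gamma\int_Y^{d_0/\delta}w^4\,dy\,dx\lesssim\frac{K^C}{Y},\qquad \int_\Gamma\int_0^{d_0/\delta}w^4\,dy\,dx\lesssim K^C(1+Z).
\end{equation}
Moreover, $\psi=\int_0^yu\,dy'$ satisfies $|\psi|\lesssim K$ for $y\le2$.
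\end{lemma}

\begin{proof}
Let $\phi=\int_0^yw\,dy'$. Then $\phi_x=-JW/\delta=O(K)$. By \eqref{E1}, the mean of $\phi$ over each component of $\Gamma$ is $O(K\sqrt y)$. Thus $|\phi|\lesssim K(1+y)^{1/2}$, which gives the last assertion. On any interval $I$ we have the Gagliardo--Nirenberg inequality
$$\int_Iw^4\,dy\lesssim\sup_I\phi^2\int_Iw_y^2\,dy+|I|^{-3}\sup_I\phi^4 .$$
By \eqref{E2}, $\iint y^2w_y^2\lesssim K^C$. We apply the inequality on $(0,1)$ and on dyadic intervals, integrate in $x$, and sum.
\end{proof}

\begin{lemma}\label{H1}
For $0<t\le T$,
\begin{equation}\label{E3}
tZ(t)+\int_0^ts\big(P+\delta^{-1}\|\nabla\pi\|^2\big)ds\lesssim K^C\sqrt t,\qquad \int_0^t\|\omega_0\|_{L^2(\Gamma)}\,ds\lesssim K^Ct^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the Leray projection and $\mathbb Q=I-\mathbb P$. We first estimate $\mathbb Q\bN$. We have
$$\bN=\bw\cdot\nabla\bw+2\bw\cdot\nabla\bu^E+f\bw^\perp+\big(\bu^E\cdot\nabla\bw-\bw\cdot\nabla\bu^E-\partial_t\bu^E\big).$$
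The bracket is divergence free and tangent to $\Gamma$, so $\mathbb Q$ annihilates it. In the collar,
$$\bw\cdot\nabla\bw=(J^{-1}ww_x+W\partial_dw)\,\be+(J^{-1}wW_x+W\partial_dW)\,\bn+O(|\bw|^2).$$
Using $\nabla^\perp=\be\,\partial_d-\bn J^{-1}\partial_x$ and $J^{-1}w_x=-\partial_dW+O(|W|)$, we find
$$|\bw\cdot\nabla\bw+\nabla^\perp(wW)|\lesssim|W||\nabla\bw|+|\bw|^2 .$$
Since $wW=0$ on $\Gamma$, $\mathbb Q$ also annihilates $\nabla^\perp(\chi(2d/d_0)wW)$. In $d>d_0/2$ we use Agmon's inequality and $\Delta\bw=\nabla^\perp\Omega'$, which give
$$\|\bw\|^2_{L^\infty(d>d_0/2)}\lesssim\|\bw\|\big(\|\bw\|+\|\tilde d\,\nabla\bw\|+\|\tilde d\,\nabla\Omega'\|\big).$$
With \eqref{hyp} and Lemmas \ref{energy} and \ref{L4} we conclude that
$$\delta^{-1}\|\mathbb Q\bN\|^2\lesssim K^CM,\qquad M:=1+Z+\delta^{1/2}\|\tilde d\,\nabla\Omega'\|,\qquad \int_0^tM\lesssim K^C\sqrt t .$$

Now we test \eqref{mom} with $-\mathbb P\Delta\bu$:
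$$\tfrac12Z'+\delta^3\|\mathbb P\Delta\bu\|^2=\delta(\bN,\Delta\bu)-\delta(\mathbb Q\bN,\Delta\bu).$$
Divergence free fields $\mathbf v\in H^2\cap H^1_0$ obey the Stokes estimate $\|\mathbf v\|_{H^2}\lesssim\|\mathbb P\Delta\mathbf v\|+\|\mathbf v\|$ (see \cite[Chapter III]{So}). Applied to $\bw+\nabla^\perp(\chi(2d/d_0)\psi^E)$, it gives $\|\nabla^2\bu\|\lesssim\|\mathbb P\Delta\bu\|+1$. Integration by parts gives $(\bu\cdot\nabla\bu,\nabla^\perp\Omega)=0$, because $\bu|_\Gamma=0$. It also gives $\delta|(\bg,\nabla^\perp\Omega)|\lesssim Z^{1/2}+\|\omega_0\|_{L^2(\Gamma)}$. Finally, $\delta|(f\bw^\perp,\Delta\bu)|\lesssim K^2P^{1/2}$, and by the trace inequality
$$\|\omega_0\|_{L^2(\Gamma)}^2\lesssim(ZP)^{1/2}+Z .$$
Thus $Z'+cP\lesssim K^CM$ with $c>0$. We multiply by $t$ and integrate, noting that $\liminf_{t\to0}tZ=0$. This bounds $Z$ and $P$. The pressure is given by $\nabla\pi=\mathbb Q(\ve\Delta\bu-\bN)$. The trace inequality now yields $\int_0^T\sqrt s\,\|\omega_0\|^2_{L^2(\Gamma)}ds\lesssim K^C$, and the last estimate follows by the Cauchy--Schwarz inequality.
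\end{proof}

\subsection{The pressure on the wall}

Let $a_0>0$ be a small absolute constant, to be fixed in the proof of Theorem \ref{entropy}, and put
$$H=\delta^{-a_0},\qquad t_0=\delta^{a_0},\qquad Q=(t_0/2,T+1)\times\Gamma\times(0,3H).$$
For large $n$ we have $K\le H$. In the rest of this section $A\preceq B$ means $A\lesssim H^CB$. Let $\nabla_\delta=(\delta\partial_x,\partial_y)$ and $\Delta_\delta=\delta^2\partial_x^2+\partial_y^2$. By Lemmas \ref{energy} and \ref{H1},
\begin{equation}\label{B1}
u,\ \ \nabla_\delta(u,\delta v),\ \ \nabla^2_\delta(u,\delta v),\ \ \omega,\ \ \nabla_\delta\omega,\ \ \pi_x,\ \ \delta^{-1}\pi_y\qquad\text{are $\preceq1$ in }L^2(Q).
\end{equation}
Since $|\delta v|\preceq\delta$, interpolation gives $\|\nabla_\delta(\delta v)\|_{L^2(Q)}\preceq\delta^{1/2}$. As $u_x=-v_y$ and $J\omega=(Ju)_y-\delta^2(v/J)_x$, it follows that
\begin{equation}\label{B2}
\|\delta u_x\|_{L^2(Q)}+\|\omega-u_y\|_{L^2(Q)}\preceq\delta^{1/2}.
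\end{equation}
The trace theorem on the curves $d=\text{const}$ and \eqref{E3} give
\begin{equation}\label{B3}
\sup_{0\le y\le3H}\|\pi_x(\cdot,\cdot,y)\|_{L^2(t_0/2,T+1;H^{-1/2}(\Gamma))}\preceq\delta^{1/2}.
\end{equation}
The flux of vorticity through the wall contains $\pi_x|_{y=0}$, and \eqref{B3} just fails to control it. The next lemma provides the missing gain. Here $k$ is the Fourier variable on each component of $\Gamma$.

\begin{lemma}\label{wall}
One has $\|(1+\delta|k|)^{-1/4}\pi_x|_{y=0}\|_{L^2((t_0,T)\times\Gamma)}\preceq1$.
\end{lemma}

\begin{proof}
By \eqref{B3} we only need to treat $m:=\delta|k|\ge1$. Let $S=uv/J$. We take the tangential component of \eqref{mom} and $J$ times its normal component, and use $uu_x+vu_y=-(uv)_y+2vu_y$. For $y\le2$ this gives
\begin{equation}\label{flat}
(\partial_t-\Delta_\delta)u+\pi_x=S_y+R_1,\qquad (\partial_t-\Delta_\delta)(\delta v)+\delta^{-1}\pi_y=-\delta S_x+R_2,
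\end{equation}
where
$$|R_1|+|R_2|\lesssim K\big(1+u^2+|\nabla_\delta(u,\delta v)|\big)+\delta y\big(|\nabla_\delta^2(u,\delta v)|+|\pi_x|+\delta^{-1}|\pi_y|\big).$$
By \eqref{B1}, $\sup_{y\le2}|\nabla_\delta(u,\delta v)|\preceq1$ in $L^2_{t,x}$. Moreover $|S|/y\lesssim K\sup_{y\le2}|u_y|$. Since $u=\psi_y$ with $|\psi|\lesssim K$, we also have $u^2\lesssim K(K+\sup_{y\le2}|u_y|)$. Therefore
\begin{equation}\label{RS}
\big\|y^{-1/4}\big(|S|/y+|R_1|+|R_2|\big)\big\|_{L^2(Q\cap\{y\le2\})}\preceq1 .
\end{equation}

Let $\vartheta\in C_c^\infty(t_0/2,T+1)$ equal $1$ on $[t_0,T]$, with $|\vartheta'|\lesssim H$. We multiply $\psi$, $\pi$ and $S$ by $\vartheta(t)\chi(y)$, and redefine $(u,v)=(\psi_y,-\psi_x)$. Then \eqref{flat} holds for all $t\in\mathbb R$ and $y>0$ with new $R_1,R_2$, and \eqref{RS} remains true for the modes $m\ge1$. Indeed, the new terms either contain $\vartheta'$ or are supported in $1\le y\le2$. All are covered by the bounds above except $\chi'\psi_t$ and $\chi'\pi/\delta$. The first is $\preceq 1$ in $L^2$, by integrating the first equation of \eqref{flat} in $y$. For the second we use $|\hat\pi|/\delta\le|k\hat\pi|$.

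We take the Fourier transform in $(t,x)$, with dual variables $(s,k)$. Let $\lambda=(is+m^2)^{1/2}$, so that $\operatorname{Re}\lambda\ge\max(m,|\lambda|/\sqrt2)$, and let
$$E(y)=e^{-my}+m\,\frac{e^{-my}-e^{-\lambda y}}{\lambda-m}.$$
Then $E(0)=1$, $E'(0)=0$ and $m^2E-E''=m(\lambda+m)e^{-\lambda y}$. The fraction is bounded by $ye^{-my}$, and by $4e^{-my}/|\lambda|$ if $|\lambda|\ge2m$. As $E'$ is $-\lambda m$ times this fraction,
$$m|E|+|E'|+y|m^2E-E''|\lesssim me^{-my/2}.$$
We multiply the two equations of \eqref{flat} by $E'$ and $ik\delta E$, add them, and integrate in $y$. The velocity contributes $\int_0^\infty(m^2E-E'')(\lambda^2-\partial_y^2)\hat\psi\,dy$, which vanishes because $\hat\psi=\hat\psi_y=0$ at $y=0$. Hence
$$-ik\hat\pi|_{y=0}=\int_0^\infty\big((m^2E-E'')\hat S+E'\hat R_1+ik\delta E\hat R_2\big)dy .$$
Since $\|my^{1/4}e^{-my/2}\|_{L^2_y}\lesssim m^{1/4}$, the lemma follows from \eqref{RS} and Plancherel's theorem.
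\end{proof}

\subsection{The entropy inequality}

We use the variables $\xi$ and $\zeta$ for the values of $u$ and $\omega$, and set
$$\eta=U(x)-\xi,\qquad b=U(x)^2-\xi^2,\qquad L=\xi\partial_x+g(x)\partial_\xi .$$
Then
\begin{equation}\label{Lb}
Lb=0,\qquad L\eta=-U'\eta .
\end{equation}
For a function $\Phi$ of $(t,x,y)$ we write
$$\la\Phi\ra(t)=\int_\Gamma\int_0^\infty\Phi\,\chi(y/H)\,J\,dy\,dx .$$
Inside this bracket, functions of $(\xi,\zeta)$ are evaluated at $(u,\omega)$. Note that $U-u=-w+o(1)$ uniformly for $y\le3H$.

\begin{definition}
A $C^2$ function $F(t,x,\xi,\zeta)$ on $(0,T]\times\Gamma\times\mathbb R^2$, independent of $n$, is \emph{admissible} if $F_{\zeta\zeta}\ge0$, if $F_\xi$, $F_\zeta$ and their first derivatives in $(x,\xi,\zeta)$ are bounded, and if for some $\sigma>0$
$$|F_x|+|F_{xx}|\lesssim1+|\xi|+|\zeta|,\qquad |F|\lesssim\zeta^2+|\eta|\one_{|\eta|>\sigma}.$$
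\end{definition}

\begin{theorem}\label{entropy}
If $F$ is admissible, then on $[t_0,T]$
\begin{equation}\label{ent}
\begin{split}
\frac{d}{dt}\la F\ra\le{}&\big\la F_t+uF_x+g^EF_\xi-F_{\xi\xi}\omega^2-2F_{\xi\zeta}\omega\omega_y-F_{\zeta\zeta}\omega_y^2\big\ra\\
&+\int_\Gamma(g^EF_\zeta-\omega_0F_\xi)(t,x,0,\omega_0)\,dx+\mathcal R(t),
\end{split}
\end{equation}
where $\int_{t_0}^T|\mathcal R|\,dt$ is negligible.
\end{theorem}

\begin{proof}
In the collar, the operator $\partial_t+\bu\cdot\nabla-\ve\Delta$ is
$$\mathcal L=\partial_t+J^{-1}\big(u\partial_x+v\partial_y-\partial_yJ\partial_y-\delta^2\partial_xJ^{-1}\partial_x\big).$$
By \eqref{mom} and \eqref{B1},
$$\mathcal Lu=g^E-J^{-1}\pi_x+e_1,\qquad \mathcal L\omega=e_2,\qquad \|e_1\|_{L^2(Q)}+\|e_2\|_{L^2(Q)}\preceq\delta .$$
At $y=0$ we have $u_y=\omega_0$ and $\omega_y=\pi_x-g^E$.

We compute $\mathcal L\big(F(t,x,u,\omega)\big)$ by the chain rule, multiply by $J\chi(y/H)$, and integrate. The term $-\delta^2J^{-2}F_{\zeta\zeta}\omega_x^2$ is nonpositive, and we drop it. By \eqref{B1} and \eqref{B2}, the other terms coming from $\delta^2\partial_xJ^{-1}\partial_x$ are $\preceq\delta^{1/2}$ in $L^1(Q)$. So are the terms with $e_1,e_2$, and the errors made in replacing $u_y$ by $\omega$ and $uF_x/J$ by $uF_x$. Since $|v|\lesssim H$, the derivatives of the cut-off contribute at most
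$$C\int_\Gamma\int_H^{2H}|F|\lesssim\int_\Gamma\int_H^{2H}(\omega^2+w^4)\lesssim K^CH^{-1}+\delta^2H,$$
by \eqref{E2} and \eqref{tail}. It remains to estimate the two pressure terms
$$I_1=\iint\chi(y/H)F_\xi\,\pi_x\,dy\,dx,\qquad I_2=\int_\Gamma F_\zeta(t,x,0,\omega_0)\,\pi_x|_{y=0}\,dx .$$

Let $r=\delta^{1/8}$ and $u^r=\int_0^1u(t,x,y+rs)j(s)\,ds$, where $j\in C_c^\infty(0,1)$ has integral one. Because $u_x=-v_y$, this averaging in $y$ also regularizes in $x$:
$$|u^r_x|+|u^r_{xy}|\preceq r^{-2}.$$
By \eqref{B1} and \eqref{B2},
$$\|u-u^r\|_{L^2(y<2H)}+\|\omega-u^r_y\|_{L^2(y<2H)}\preceq r,\qquad \|\omega_0-u^r_y|_{y=0}\|_{L^2_{t,x}}\preceq r^{1/2}.$$
In $I_1$ we replace $(u,\omega)$ by $(u^r,u^r_y)$, and use \eqref{B1} for the difference and \eqref{B3} for the rest. This gives $\int_{t_0}^T|I_1|\preceq r+\delta^{1/2}r^{-2}$.

For $I_2$, let $\Phi=F_\zeta(t,x,0,\omega_0)$ and $\Phi^r=F_\zeta(t,x,0,u^r_y|_{y=0})$. The trace inequality for $F_\zeta(t,x,0,\omega)$ on $0<y<1$ shows that $(1+\delta|k|)^{1/2}\Phi\preceq1$ in $L^2_{t,x}$. The same holds for $\Phi^r$, since $\delta r^{-2}\le1$. By interpolation,
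$$\|(1+\delta|k|)^{1/4}(\Phi-\Phi^r)\|_{L^2_{t,x}}\preceq r^{1/4}.$$
Lemma \ref{wall} and \eqref{B3} now give $\int_{t_0}^T|I_2|\preceq r^{1/4}+\delta^{1/2}r^{-2}$.

Altogether $\int_{t_0}^T|\mathcal R|\lesssim H^C\delta^{1/32}+K^CH^{-1}$ with an absolute exponent $C\ge1$. We fix $a_0=1/(64C)$, and this quantity is negligible.
\end{proof}

\section{Blowup of the normal velocity}

We now show that \eqref{ent} and the estimates of Section 2 cannot hold for every $T$. We fix a smooth convex function $G\ge0$ which vanishes exactly on $(-\infty,0]$ and has $G'=1$ on $[1,\infty)$. We put $c_0=1+\max|U|$.

The first step is to bound the velocity and the vorticity independently of $K$, outside a negligible set. For $\sigma>0$ let
$$R=(U^2+\sigma^2)^{1/2},\qquad \Lambda_\sigma=U^2/\sigma+4R,\qquad \alpha(t)=A^{-1}\Big(\frac t{1+t}\Big)^{1/2},$$
where $A\ge1$ is a large constant depending only on $U$.

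\begin{lemma}\label{max}
For all $\sigma>0$ and $N>0$, the following quantities are negligible:
\begin{gather}
\sup_{[t_0,T]}\la\one_{b<-\sigma^2}\ra,\qquad \int_{t_0}^T\la(u^2+\omega^2\one_{|u|\le N})\one_{b<-\sigma^2}\ra\,dt,\label{M1}\\
\int_{t_0}^T\la\omega^2\one_{|u|\le N}\one_{\alpha|\omega|>\Lambda_\sigma}\ra\,dt,\qquad \int_{t_0}^T\int_\Gamma|\omega_0|\one_{\alpha|\omega_0|>\Lambda_\sigma}\,dx\,dt .\label{M2}
\end{gather}
\end{lemma}

\begin{proof}
We first take $F=G\big((c_0^2-b)^{1/2}-c_0-\sigma'(1+t)\big)$, with $\sigma'>0$ so small that the argument exceeds $\sigma'$ when $b<-\sigma^2$ and $t\le T$. This function is admissible and convex in $\xi$, and $F_\xi=0$ at $\xi=0$. Since $Lb=0$ and $g^E\to g$, we have $F_t+\xi F_x+g^EF_\xi\le0$ for large $n$. By \eqref{E1}, $\la F\ra(t_0)\lesssim K^2\sqrt{t_0}$. Hence $\sup\la F\ra$ and $\int\la F_{\xi\xi}\omega^2\ra$ are negligible. This proves \eqref{M1}; for the term $u^2$ we also use \eqref{tail} and the Cauchy--Schwarz inequality.

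For \eqref{M2} we take $F=G(\Theta)$ with
$$\Theta=\pm\alpha(\zeta+A\xi)-b/\sigma-2R .$$
In this formula $\xi$ is replaced by a smooth truncation, equal to $\xi$ for $|\xi|\le\max R$ and locally constant for large $|\xi|$. For small $|\eta|$ we have $\Theta\le\alpha|\zeta|-\sigma/2$. Thus $F\lesssim\alpha^2\zeta^2+\one_{|\eta|>\sigma''}$ for some $\sigma''>0$. It follows that $F$ is admissible, and that $\la F\ra(t_0)\lesssim K^C\sqrt{t_0}$ by \eqref{E1} and \eqref{E3}. The terms of \eqref{ent} containing $G''$ have a nonpositive sum, and we drop them.

Consider a point where $b\ge-\sigma^2/4$ and $\Theta\ge0$. There $|\xi|\le R$ and $z:=\pm\alpha\zeta\ge3R/4$. We have $A\alpha\le1$ and $\alpha'/\alpha\le(A\alpha)^{-2}$, and for large $n$ also $|g^E-g|\le\sigma$. Hence, with $C$ depending only on $U$,
\begin{gather*}
\Theta_t\le3(A\alpha)^{-2}z,\qquad \Theta_{\xi\xi}\zeta^2=2\zeta^2/\sigma\ge\zeta^2/\sigma+\tfrac34\alpha^{-2}z,\\
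\xi\Theta_x+g^E\Theta_\xi=\pm A\alpha g^E+2\xi(g^E-g)/\sigma-2\xi R'\le C(A\alpha)^{-2}z .
\end{gather*}
For $A$ large we conclude that
$$\Theta_t+\xi\Theta_x+g^E\Theta_\xi-\Theta_{\xi\xi}\zeta^2\le-\zeta^2/\sigma .$$
If in addition $\xi=0$, then $g^E\Theta_\zeta-\zeta\Theta_\xi=\pm\alpha g^E-Az\le-\alpha|\zeta|$.

On the set $b<-\sigma^2/4$, the integrand in \eqref{ent} is at most a constant times $t^{-1/2}(1+|\omega|)+|u|+\omega^2\one_{|u|\le N'}$ for some $N'$. Its contribution is negligible by \eqref{M1}, the Cauchy--Schwarz inequality and $\int Z\lesssim K^2$. Therefore
$$\int_{t_0}^T\la G'(\Theta)\omega^2\one_{b\ge-\sigma^2/4}\ra\,dt+\int_{t_0}^T\int_\Gamma G'(\Theta)|_{y=0}\,\alpha|\omega_0|\,dx\,dt$$
is negligible. If $b\ge-\sigma^2/4$ and $\alpha|\zeta|>\Lambda_\sigma$, then $\Theta\ge\sigma$ for one choice of the sign. Together with \eqref{M1} this proves \eqref{M2}, with an extra factor $\alpha$ in the wall term. To remove the factor, we split the time interval at $\delta^c$ with $c$ small, and use \eqref{E3} for $t<\delta^c$.
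\end{proof}

In particular, since $1/\alpha$ is integrable at $t=0$,
\begin{equation}\label{wallL1}
\limsup_{n\to\infty}\int_{t_0}^T\int_\Gamma|\omega_0|\,dx\,dt\le C(1+T),
\end{equation}
where $C$ depends only on $U$ and $\Gamma$.

By \eqref{rear}, $U$ changes sign on a closed curve. So it is positive on an interval $(x_-,0)$ and vanishes at $x_-$. We can therefore choose $x_*$ and $\ell>0$ such that $[x_*-3\ell,x_*+3\ell]\subset(x_-,0)$ and $g>0$ on this interval. The next lemma says that reversed flow does not reach $x_*$.

\begin{lemma}\label{noback}
For every $\sigma>0$, the quantity $\int_{t_0}^T\la\one_{|x-x_*|<\ell}\one_{u<-3\sigma}\ra\,dt$ is negligible.
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is small. For $\ell<r\le3\ell$ let $X(x;r)=\chi(2+(|x-x_*|-r)/\ell)$. This function is smooth, and positive exactly for $|x-x_*|<r$. On its support $0<g^E<g_*:=1+\max|g|$ for large $n$.

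Let $t_1=\ell/c_0$. For $t\le t_1$ we take $F=X(x;3\ell-c_0t)\,G(-\xi-\sigma)$. It is convex in $\xi$, vanishes near $\xi=0$, and satisfies $F_t+\xi F_x+g^EF_\xi\le0$ for $|\xi|\le c_0$. By \eqref{ent}, \eqref{E1} and \eqref{M1},
\begin{equation}\label{start}
\sup_{[t_0,t_1]}\la\one_{|x-x_*|<3\ell/2}\one_{u<-2\sigma}\ra\quad\text{is negligible.}
\end{equation}

We continue in steps of length $h=\sigma/g_*$. Let $N=\lceil T/h\rceil+1$, and for $1\le j\le N$ set
$$t_j=t_1+(j-1)h,\qquad r_j=\tfrac32\ell-13\sigma h(j-1),\qquad s_j=2\sigma+(j-1)\sigma/N .$$
For small $\sigma$ we have $h\le t_1/2$ and $r_N>\ell$. It suffices to show that
$$\mathcal M_j=\int_{t_j-h}^{t_j}\la\one_{|x-x_*|<r_j}\one_{u<-s_j}\ra\,dt$$
is negligible for each $j\le N$. For $j=1$ this follows from \eqref{start}. Assume it for some $j<N$.

We first control a window of slow velocities. For $t'=t-t_j+h\in[0,2h]$ let
$$F=X(x;r_j-6\sigma t')\,(p_1)_+^3(p_2)_+^3,\qquad p_1=\xi+6\sigma-g_*t',\qquad p_2=-s_j-\xi .$$
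On its support $-6\sigma\le\xi\le-2\sigma$. Hence $F_t+\xi F_x+g^EF_\xi\le0$, and there is no wall term. Since $p_1+p_2\ge\sigma$ and
$$\partial_\xi^2(p_1p_2)^3=6p_1p_2\big((p_1+p_2)^2-5p_1p_2\big),$$
we have $F_{\xi\xi}\ge-C_\sigma F$. By \eqref{M2}, $-\la F_{\xi\xi}\omega^2\ra$ is then at most a constant times $\la F\ra$, up to a term with negligible time integral. We apply Gronwall's inequality and average over starting times in $(t_j-h,t_j)$. This shows that $\sup_{[t_j,t_{j+1}]}\la F\ra$ is negligible. Consequently, with $I=[-s_{j+1},-(s_j+s_{j+1})/2]$, the set
$$\Sigma=\{t_j<t<t_{j+1},\ |x-x_*|<r_{j+1},\ y<H,\ u\in I\}$$
has negligible measure.

Faster reversed flow has to be joined to the wall through this window. Let $B$ be the set of $(t,x)$ in the same range for which $u(t,x,y)<-s_{j+1}$ at some $y<H$. Since $u=0$ at $y=0$,
$$|I|\,|B|\le\int_\Sigma|u_y|\lesssim K|\Sigma|^{1/2}.$$
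So $|B|$ is negligible. Where $u<0$ and $|x-x_*|<3\ell$, the function $|w|$ is bounded below. Thus \eqref{tail} gives $\mathcal M_{j+1}\lesssim Y|B|+K^C/Y$ for $1\le Y\le H$. Taking $Y=\delta^{-c}$ with $c$ small completes the induction.
\end{proof}

We now let $n\to\infty$. Define
$$\mathcal X=\{(t,x,\xi,\zeta):t>0,\ (\eta,\zeta)\ne(0,0)\},\qquad \mathcal O=\{(x,\xi):|x-x_*|<\ell,\ \xi<0\}.$$
Given measures $\mu$ on $\mathcal X$ and $\mu_0$ on $(0,\infty)\times\Gamma\times\mathbb R_\zeta$, we denote by $[\Phi]$ the time marginal of $\Phi\mu$, and by $[\Phi]_0$ that of $\Phi|_{\xi=0}\,\mu_0$. Relations between such quantities are meant in the sense of distributions in $t$.

\begin{lemma}\label{limit}
There are nonnegative Radon measures $\mu,\mu_0$, a function $q$ on $\mathcal X$ and constants $C,\lambda_0>0$ with the following properties.

{\rm(i)} One has $|\xi|\le|U|$ on the support of $\mu$, and $\alpha|\zeta|\le7|U|$ on the supports of $\mu$ and $\mu_0$. The $(t,x)$-marginal of $\mu_0$ is $dt\,dx$, and $[\one_{\mathcal O}]=0$.

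{\rm(ii)} One has $[|\eta|]\le Ce^{\lambda_0t}$, and $[\zeta^2+q^2]$ is finite on compact subsets of $(0,\infty)$.

{\rm(iii)} If $c(t,x,\xi)$ is smooth and vanishes near $\eta=0$, then
\begin{align}
\frac d{dt}[c]&=[c_t+Lc-c_{\xi\xi}\zeta^2]-[c_\xi\zeta]_0,\label{K1}\\
[c_\xi\zeta]&=-[c]_0 .\label{K2}
\end{align}
If $c(x,\xi)$ is smooth and vanishes on $\eta=0$, and $a(x,\xi)\ge0$ is smooth, then
\begin{align}
[c_\xi\zeta^2+cq]&=-[c\zeta]_0,\label{K3}\\
\frac d{dt}[a\zeta^2]&\le[\zeta^2La-a_{\xi\xi}\zeta^4-4a_\xi\zeta^2q-2aq^2]+[2ag\zeta-a_\xi\zeta^3]_0 .\label{K4}
\end{align}
\end{lemma}

\begin{proof}
We need three bounds that do not involve $K$. First, we test the equation for $\bw$ with $\bw$ and use $\Delta\bu=\nabla^\perp\Omega$ to get
$$\frac d{dt}\|\bw\|^2+\ve\|\Omega'\|^2\lesssim\|\bw\|^2+\ve+\delta\int_\Gamma|\omega_0|\,dx .$$
Since $\|\bw(t_0)\|^2=o(\delta)$, \eqref{wallL1} shows that $\int_{t_0}^T\la\omega^2\ra\,dt\lesssim1$.

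Second, we take $F=\sigma G(e^{-\lambda't}|\eta|/\sigma-1)$ with $\lambda'=1+\max|U'|$. It is convex in $\xi$, $|F_\xi|\le1$, and by \eqref{Lb} $F_t+\xi F_x+g^EF_\xi\le0$ for large $n$. Hence $\la F\ra(t)\le C(1+t)+o(1)$, with $C$ independent of $\sigma$.

Third, for $0\le\vartheta\in C_c^\infty(0,\infty)$ the choice $F=\vartheta(t)((1+\zeta^2)^{1/2}-1)$ gives
$$\int\vartheta\,\la\omega_y^2(1+\omega^2)^{-3/2}\ra\,dt\lesssim1 .$$

Along a subsequence we therefore have, for all $\Phi\in C_c(\mathcal X)$,
$$\int\la\Phi\ra\,dt\to\int\Phi\,d\mu,\qquad \int\la\Phi\,\omega_y\ra\,dt\to\int\Phi q\,d\mu .$$
If $\Phi\ge0$, then also $\int\Phi q^2d\mu\le\liminf\int\la\Phi\,\omega_y^2\ra\,dt$, because $\omega_y^2\ge2\Phi_1\omega_y-\Phi_1^2$ for every $\Phi_1\in C_c(\mathcal X)$. Let $\mu_0$ be the limit of the images of $dt\,dx$ under $(t,x)\mapsto(t,x,\omega_0)$. Then (i) follows from Lemmas \ref{max} and \ref{noback}, since $\inf_\sigma\Lambda_\sigma\le7|U|$. Property (ii) follows from (i) and the three bounds. Below we use the limit defining $q$ only for $\Phi$ supported in $\zeta\ne0$, so we may set $q=0$ on $\zeta=0$.

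By (i), in proving (iii) we may assume that $a$ and $c$ have compact support in $\xi$. The identity \eqref{K1} is the limit of \eqref{ent} for $F=\pm\vartheta c$; large values of $\omega$ and $\omega_0$ do not contribute, by Lemma \ref{max}. Integrating by parts in $\la\partial_y(c(t,x,u))\ra$ and using \eqref{B2} and \eqref{tail} gives \eqref{K2}. In the same way, for $j\in C_c^\infty(\mathbb R\setminus\{0\})$, the expression $\la\partial_y(c(x,u)j(\omega))\ra$ gives
$$[c_\xi\zeta j+cj'q]=-[cj]_0 .$$
We let $j\to\zeta$, with $j'$ bounded and $j'\to1$ for $\zeta\neq0$. Since $|c|\lesssim|\eta|$, dominated convergence gives \eqref{K3}.

For \eqref{K4}, let $j(\zeta)$ be smooth and vanish near $0$, with $0\le j''\le2$. Choose $\Lambda$ with $\Lambda>2\max\Lambda_1/\alpha$ on the support of $\vartheta$. Let $j_1$ be smooth and convex, zero for $|\zeta|\le\Lambda/2$, affine for large $|\zeta|$, and strictly convex for $\Lambda\le|\zeta|\le2\Lambda$. If $j_1''$ is large enough there, then
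$$F=\vartheta\big(a\,j(\zeta)\chi(|\zeta|/\Lambda)+j_1(\zeta)\big)$$
is admissible and $F_{\zeta\zeta}\ge\vartheta aj''\chi(2|\zeta|/\Lambda)$. The other terms of \eqref{ent} involving $j_1$ tend to zero by Lemma \ref{max}. We pass to the limit in $n$, and then let $j''\to2$ for $\zeta\ne0$. By (ii) and dominated convergence we obtain \eqref{K4}.
\end{proof}

From here on we use only Lemma \ref{limit}, and constants do not depend on time. By \eqref{rear} we can choose $x_*<x_1<x_2<0$ and $\lambda\in(0,1)$ such that
\begin{equation}\label{x1}
U'\le-\lambda\ \text{ on }[x_1,0],\qquad U\ge U(x_1)\ \text{ on }[x_*,x_1].
\end{equation}
The slow and reversed fluid over $[x_1,x_2]$ is described by the compact set
$$\mathcal K=\{(x,\xi):x_1\le x\le x_2,\ -U\le\xi\le U/2\}.$$
In the Appendix we construct a weight $\rho(x,\xi)\ge0$, smooth and compactly supported in $\{\eta>0\}$, such that
\begin{equation}\label{rho}
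\rho>0\ \text{ on }\mathcal K,\qquad L\rho\ge(\lambda_0+2)\rho\ \text{ outside }\mathcal O .
\end{equation}

\begin{lemma}\label{slow}
For $t\ge1/2$,
$$[\one_{\mathcal K}]\le Ct,\qquad \int_{1/2}^t[\one_{\mathcal K}]\le Ct,\qquad [\eta\,\one_{x_1\le x\le x_2}]\le Ct^2 .$$
\end{lemma}

\begin{proof}
By \eqref{K4} with $a=1$, we have $\frac d{dt}[\zeta^2]+2[q^2]\le C$ for $t>1/8$. Hence $[\zeta^2]+\int_{1/4}^t[q^2]\le Ct$ for $t\ge1/4$.

We combine \eqref{K1} for $c=\rho$ with \eqref{K3} for $c=\rho_\xi$. Since $[\one_{\mathcal O}]=0$, and $\rho_\xi^2\le C\rho$ for a smooth nonnegative function of compact support,
$$\frac d{dt}[\rho]=[L\rho+\rho_\xi q]\ge(\lambda_0+1)[\rho]-C[q^2].$$
As $[\rho]\le C[|\eta|]\le Ce^{\lambda_0t}$, integration from $t$ to infinity gives
$$[\rho](t)\le C\int_t^\infty e^{-(s-t)}[q^2](ds).$$
This implies the first two estimates.

Next let $c=\sigma G(b/\sigma-1)$. Then $Lc=0$, $-c_{\xi\xi}\le2$, and $c_\xi=0$ at $\xi=0$. Also $c\le C|\eta|$ on the support of $\mu$. So \eqref{K1} gives $[c]\le Ct^2$, and letting $\sigma\to0$ we get $[b]\le Ct^2$. For $x_1\le x\le x_2$ we have $\eta\le C(b+\one_{\mathcal K})$ on the support of $\mu$, which gives the last estimate.
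\end{proof}

Let $\varphi(x)$ be supported in $[x_1,0]$, smooth and nondecreasing for $x<0$, and equal to $1$ on $[x_2,0)$, with $\varphi(0)=0$. We write $\varphi'$ for its derivative in $x<0$. Where $\varphi>0$, the support of $\mu$ lies in $0\le\eta\le2U$. The function $\varphi$ may be used in Lemma \ref{limit}(iii) as if it had no jump at $x=0$. Indeed, $|\xi|\le C|x|$ on the support of $\mu$. So $L$ applied to the cut-off $1-\chi(-x/s)$ is bounded there, and tends to zero pointwise as $s\to0$.

\begin{lemma}\label{fisher}
For $t\ge1$ one has $[\varphi^2\zeta^2/\eta]+[\varphi^2\eta]\le Ct^3$. In particular $\mu$ gives no mass to $\{\varphi>0,\ \eta=0\}$.
\end{lemma}

\begin{proof}
For $\sigma>0$ put
$$\eta_\sigma=\eta+\sigma,\qquad \tilde q=q+\zeta^2/\eta_\sigma,\qquad I=[\varphi^2\zeta^2/\eta_\sigma],\qquad D=[\varphi^2\tilde q^2/\eta_\sigma].$$
We apply \eqref{K4} with $a=\varphi^2/\eta_\sigma$, cut off where $\eta<-\sigma/2$. Then
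$$a_{\xi\xi}\zeta^4+4a_\xi\zeta^2q+2aq^2=2\varphi^2\tilde q^2/\eta_\sigma,$$
and $La\le C\varphi\varphi'/\eta_\sigma$ by \eqref{Lb} and \eqref{x1}. For $t>1/2$ the wall term is bounded uniformly in $\sigma$, because $|\zeta|\le CU$. Thus
$$I'+2D\le C[\varphi\varphi'\zeta^2/\eta_\sigma]+C .$$
For $h=\varphi\varphi'$ or $h=\varphi^2$, the identity \eqref{K3} with $c=h\eta/\eta_\sigma$ gives
$$[h\zeta^2/\eta_\sigma]\le[h\eta\tilde q/\eta_\sigma]+C\le\big[h\,\eta^{1/2}\eta_\sigma^{-1/2}|\tilde q|\big]+C .$$
The first choice of $h$ and Lemma \ref{slow} yield $I'+D\le C[\varphi'^2\eta]+C\le Ct^2$. The second yields
$$2(t-\tfrac12)I\le(t-\tfrac12)^2D+[\varphi^2\eta]+C\qquad\text{for }\tfrac12<t<2 .$$
By Lemma \ref{limit}(ii) it follows that $((t-\frac12)^2I)'\le C$ on this interval. Hence $I\le Ct^3$ for $t\ge1$, uniformly in $\sigma$. Letting $\sigma\to0$ we obtain the bound on $[\varphi^2\zeta^2/\eta]$.

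Now let $c=\varphi^2\sigma G(e^{-\lambda t}\eta/\sigma-1)$. On the support of $\mu$, by \eqref{Lb} and \eqref{x1},
$$c_t+Lc\ge-Ce^{-\lambda t}\one_{\mathcal K},\qquad |c_\xi|\le e^{-\lambda t},\qquad c_{\xi\xi}\le Ce^{-\lambda t}\varphi^2/\eta .$$
So \eqref{K1} gives $\frac d{dt}[c]\ge-Ct^3e^{-\lambda t}$ for $t>1$. Since $\eta$ is bounded, $[c]=0$ for large $t$. Therefore $[c]\le Ct^3e^{-\lambda t}$, uniformly in $\sigma$. As $\sigma\to0$, $c$ tends to $e^{-\lambda t}\varphi^2\eta$, and the lemma follows.
\end{proof}

\textbf{Proof of Theorem \ref{main}.}
For $0<\theta\le1/2$ and $0<\sigma\le1$ we define the Lyapunov functional
$$\mathcal G(t)=[\varphi^2\Phi(\eta)],\qquad \Phi(\eta)=(\eta+\sigma)^\theta-\sigma^\theta .$$
For $\eta\ge0$ the function $\Phi$ is concave, and
$$0\le\Phi\le\min(\eta^\theta,\sigma^{\theta-1}\eta),\qquad \eta\Phi'\ge\theta\Phi .$$
By Lemma \ref{fisher}, $\mathcal G\le C\sigma^{\theta-1}t^3$ for $t\ge1$.

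The identity \eqref{K1} holds for $c=\varphi^2\Phi$ and $t>1$. To see this, multiply $c$ by $1-\chi(\eta/s)$. The additional terms are at most $C_\sigma\varphi^2(\eta+\zeta^2/\eta)\one_{s\le\eta\le2s}$, and by Lemma \ref{fisher} they disappear as $s\to0$.

The wall term is bounded uniformly in $\theta$ and $\sigma$, because $|\Phi'(U)\zeta|\le CU^\theta$. On the support of $\varphi'\mu$ we have $\xi\ge U/2$ outside $\mathcal K$. Using \eqref{Lb} and \eqref{x1} we obtain
\begin{equation}\label{Lyap}
\mathcal G'\ge\lambda\theta\,\mathcal G+\big[\varphi\varphi'U\Phi+\varphi^2|\Phi''|\zeta^2\big]-C-C[\one_{\mathcal K}].
\end{equation}

Fix a nonzero $h\in C_c^\infty(x_1,x_2)$ with $0\le h\le\min(\varphi\varphi'U,\varphi^2)$. Let $j\in C_c^\infty(0,\infty)$ satisfy $0\le j\le(\Phi|\Phi''|)^{1/2}$. By the inequality of arithmetic and geometric means, and \eqref{K2} with $c=h\int_0^\eta j$,
$$\big[\varphi\varphi'U\Phi+\varphi^2|\Phi''|\zeta^2\big]\ge2[h\,j(\eta)\zeta]=2\int h(x)\int_0^{U(x)}j\,d\eta\,dx .$$
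We let $j$ increase to $(\Phi|\Phi''|)^{1/2}$. As $\sigma\to0$ this function tends to $(\theta(1-\theta))^{1/2}\eta^{\theta-1}$, whose integral over $(0,U)$ is $((1-\theta)/\theta)^{1/2}U^\theta$. By Fatou's lemma, for each $\theta$ we can fix $\sigma$ so that \eqref{Lyap} becomes
$$\mathcal G'\ge\lambda\theta\,\mathcal G+c_1\theta^{-1/2}-C-C[\one_{\mathcal K}],$$
with $c_1>0$ and $C$ independent of $\theta$.

We multiply by $\lambda\theta e^{-\lambda\theta(t-1)}$ and integrate over $(1,\infty)$. Since $\mathcal G$ is nonnegative and grows at most polynomially,
$$c_1\theta^{-1/2}\le C+C\lambda\theta\int_1^\infty e^{-\lambda\theta(t-1)}[\one_{\mathcal K}]\,dt .$$
By the second estimate of Lemma \ref{slow}, the right-hand side is bounded independently of $\theta$. For small $\theta$ this is impossible. Hence the sequence chosen at the beginning of Section 2 does not exist, and the theorem is proved. \qed

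\medskip
\textbf{Proof of Theorem \ref{body}.}
Let $\mathcal T$ map $\mathcal D$ conformally onto the exterior of the unit disc, with $\mathcal T(\infty)=\infty$. It is smooth up to $\Gamma$, and $\mathcal T'\ne0$ there. After a rotation of the disc, the complex potential of $\bu^E$ is $c(\mathcal T+1/\mathcal T)$ with $c>0$. Thus $\bu^E$ is bounded, $\nabla\bu^E\in H^m$ for all $m$, and $U=\pm2c|\mathcal T'|\sin(\arg\mathcal T)$. This function has two simple zeros, with slopes of opposite signs. So \eqref{rear} holds at one of them, and Theorem \ref{main} applies with $\bar\bu=\bu^E$. \qed

\section*{Appendix: Construction of the weight $\rho(x,\xi)$}

Let $\Psi_s$ be the flow of $L$, that is, of the system $\dot x=\xi$, $\dot\xi=g(x)$. It preserves $b$. We claim that every orbit starting in $\mathcal K$ reaches $\mathcal O$ in finite time, and stays in $\{\eta>0\}$ until then.

If $\xi\ge0$ initially, then $b\ge\frac34U(x_2)^2>0$. As long as $\xi\ge0$, the point $x$ stays in the part of $[x_1,0)$ where $U^2\ge b$. There $g\le-\lambda\sqrt b$, so $\xi$ becomes negative in finite time.

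Suppose now that $\xi=\xi'<0$ at a point $x'\in[x_1,0)$. By \eqref{x1}, $U\ge U(x')$ on $[x_*,x']$, so $\xi^2=U^2-b\ge\xi'^2$ there. The orbit therefore moves to the left with speed at least $|\xi'|$ and reaches $x_*$. In both stages $\eta>0$, which proves the claim.

For $z\in\mathcal K$ choose $t_z>0$ as in the claim, with $\Psi_{t_z}(z)\in\mathcal O$. Let $0\le\phi_z\in C_c^\infty(\mathcal O)$ be positive at $\Psi_{t_z}(z)$, and set
$$\rho_z=\int_0^{t_z}e^{-(\lambda_0+2)s}\,\phi_z\circ\Psi_s\,ds .$$
Then $\rho_z(z)>0$. If the support of $\phi_z$ is small enough, $\rho_z$ has compact support in $\{\eta>0\}$. Integration by parts in $s$ gives
$$L\rho_z=(\lambda_0+2)\rho_z+e^{-(\lambda_0+2)t_z}\phi_z\circ\Psi_{t_z}-\phi_z ,$$
so $L\rho_z\ge(\lambda_0+2)\rho_z$ outside $\mathcal O$. Finitely many of the sets $\{\rho_z>0\}$ cover $\mathcal K$. The sum of the corresponding functions $\rho_z$ satisfies \eqref{rho}.

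\end{document}
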